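\documentclass[11pt,notitlepage]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

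\title{Hermitian Mackey functors and the levels of local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $r\geq 3$ we construct a normal noetherian local domain in which $-1$ is a sum of $2^r-1$ squares and of no fewer. Baeza proved in 1975 that a finite level of a semilocal ring has the form $2^r$ or $2^r-1$, and our examples show that all of these values occur. They have Krull dimension $2^{r-1}$, and we prove that no smaller dimension is possible.

To bound the level from below we lift the sum of squares to a Hermitian form over the Burnside Mackey functor of a ring. In characteristic $2$ the classical form degenerates to the square of a linear form, whereas its lift retains enough information to locate all the points of odd degree on a suitable quadric.
\end{abstract}

\tableofcontents

\section*{Introduction}

In \cite{Pf65} Pfister determined the possible levels of fields. The level $s(A)$ of a non-zero commutative ring $A$ is the least number of squares in $A$ whose sum is $-1$, and it is infinite if there is no such sum. A finite level of a field is a power of $2$, and every power of $2$ occurs. For general rings there is no restriction. Dai, Lam and Peng deduced from the Borsuk--Ulam theorem that
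\[
D_j:=\Z[x_1,\dots,x_j]/(1+x_1^2+\dots+x_j^2)
\]
has level $j$ for every $j\geq 1$ \cite{DLP}.

Local rings lie between these two cases. By work of Knebusch and Baeza, Pfister's theorem extends to semilocal rings in which $2$ is invertible \cite{Kn,Ba78}. Without this hypothesis, Baeza showed that a finite level is of the form
\[
2^r\qquad\text{or}\qquad 2^r-1
\]
(see \cite{Ba75}, and \cite[Ch.~3]{Pf95} for background on levels of rings). The ring $\Z/4$ has level $3$. Baeza's theorem leaves open whether the values $7,15,31,\dots$ occur, and to our knowledge no example with any of these levels has been known. We show in \S\ref{secmain} that they all do.

\begin{thm}\label{thmA}
For every $r\geq 3$ there is a normal local domain, essentially of finite type over $\Z$, of Krull dimension $2^{r-1}$ and level $2^r-1$. Its field of fractions has level $2^{r-1}$.
\end{thm}

Together with Baeza's theorem, this determines the set of levels of local and of semilocal rings. It also yields an example that is very easy to write down, since the level of the Dai--Lam--Peng ring survives localization at exactly one prime.

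\begin{cor}\label{corA}
Let $r\geq 3$ and let $\fp$ be a prime ideal of $D=D_{2^r-1}$. Then
\[
s(D_\fp)=\begin{cases}
2^r-1&\text{if }\fp=(2,\,x_1-1,\dots,x_{2^r-1}-1),\\
2^{r-1}&\text{otherwise.}
\end{cases}
\]
\end{cor}

The dimension in Theorem \ref{thmA} is optimal. More precisely, we determine which levels occur in each dimension.

\begin{thm}\label{thmB}
Let $\delta\geq 0$ and $s\geq 1$ be integers. There is a noetherian local ring of Krull dimension $\delta$ and level $s$ if and only if one of the following holds:
\begin{enumerate}[i)]
\item $s$ is a power of $2$,
\item $s=3$,
\item $s=2^r-1$ for some $r\geq 3$ with $2^{r-1}\leq \delta$.
\end{enumerate}
\end{thm}

The usual way of bounding a level from below is to map to a simpler ring, and the obvious candidates are useless here. If a local ring has level $2^r-1$ with $r\geq 3$, then every field to which it maps has level at most $2^{r-1}$. Its residue characteristic is $2$, so its completion is a $\Z_2$-algebra and has level at most $4$. Moreover the form $x_1^2+\dots+x_n^2$ becomes the square of a linear form over the residue field.

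We get around this with a refinement of the sum of squares, which resembles an idea of Dotto and Ogle \cite{DO}. They define Hermitian forms over a Mackey functor, whose fixed points refine the classical notion of symmetry. They observe that an invariant which vanishes for forms over $\Z$ can become non-trivial once the forms are lifted to the Burnside Mackey functor $\A$, and that the remaining problem is to control the kernel of the rank map $d\colon\A\to\underline{\Z}$. They apply this to the Novikov conjecture by means of a trace map. We state our refinement in their algebraic language. Over a ring $R$, the sum of squares lifts to a form
\[
\Theta\colon R^n\longrightarrow \A_R(\ast)
\]
with values in the fixed points of a Burnside Mackey functor $\A_R$. If $R$ is a discrete valuation ring in which $2$ has odd valuation, then the kernel of $d$ dies in the residue field. Hence a zero of the classical form reduces to a zero of $\Theta$. The gain is that $\Theta$, unlike the classical form, has large subspaces in characteristic $2$ on which it vanishes along a single line.

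Such a subspace gives a quadric of dimension $2^{r-1}-1$ over a $2$-adic field, all of whose points of odd degree specialize to one point. Our example is the local ring at that point. A representation of $-1$ by $2^{r-1}$ squares in this ring would define a rational map to a second quadric, taking all these points to integral points. This is impossible because the map has odd degree, by a special case of Rost's degree formula \cite{Me}. Theorem \ref{thmB} rests on a $2$-adic approximation argument, combined with a stable range argument of the type used in \cite{EO,MKV}. The approximation argument also reproves Baeza's restriction for local rings of residue characteristic $2$.

Our examples are singular, and we do not know whether a regular local ring can have level $2^r-1$ with $r\geq 3$.

The paper is organized as follows. In \S\ref{secone} we introduce the Burnside Mackey functor of a ring and study the zeros of $\Theta$. In \S\ref{sectwo} we construct the local ring of Theorem \ref{thmA} and prove that its level exceeds $2^{r-1}$. In \S\ref{secthree} we give criteria under which $2^r-1$ squares can be traded for $2^{r-1}$. The main results are deduced in \S\ref{secmain}.

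\subsection*{Notation and conventions}

Rings are commutative and unital. Throughout the paper
\[
r\geq 3,\qquad n=2^r,\qquad h=2^{r-1},\qquad m=h-1.
\]
We write $\langle x,y\rangle=\sum_i x_iy_i$. A vector $x$ is isotropic if $\langle x,x\rangle=0$, and unimodular if its coordinates generate the unit ideal. A local ring $A$ has level at most $j$ precisely when $A^{j+1}$ contains a unimodular isotropic vector. A ring map $A\to A'$ gives $s(A')\leq s(A)$. A bar denotes reduction modulo the maximal ideal of a local ring. We fix a square root $\sqrt{-7}\in\Z_2$.

We quote two results on levels.
\begin{enumerate}
\item[(P)] A finite level of a field is a power of $2$. The function field of the quadric $1+x_1^2+\dots+x_j^2=0$ over a subfield of $\R$ has level equal to the largest power of $2$ not exceeding $j$ \cite{Pf65,Pf95}.
\item[(K)] A finite level of a local ring in which $2$ is invertible is a power of $2$ \cite{Kn,Ba78}.
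\end{enumerate}
The second is used only for the cases of Theorem \ref{thmB} and Corollary \ref{corA} in which $2$ is invertible.

\section{Hermitian forms over the Burnside Mackey functor}\label{secone}

\subsection{The Burnside Mackey functor of a ring}

We need Hermitian Mackey functors \cite[\S1.1]{DO} only over a commutative ring $R$ with the trivial involution. In this case such a functor $M$ consists of an Abelian group $M(\ast)$, homomorphisms
\[
\res\colon M(\ast)\longrightarrow R,\qquad T\colon R\longrightarrow M(\ast),
\]
and an action of the multiplicative monoid of $R$ on $M(\ast)$ by homomorphisms. These are required to satisfy
\begin{enumerate}[i)]
\item $\res T(c)=2c$,
\item $\res(b\cdot\xi)=b^2\res(\xi)$ and $b\cdot T(c)=T(b^2c)$,
\item $(b+b')\cdot\xi=b\cdot\xi+b'\cdot\xi+T(bb'\res(\xi))$ and $0\cdot\xi=0$.
\end{enumerate}
Symmetric bilinear forms over $R$ are the Hermitian forms over the functor $\underline{R}$, which has $\underline{R}(\ast)=R$, $\res=\mathrm{id}$, $T(c)=2c$ and $b\cdot\xi=b^2\xi$.

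\begin{definition}
The Burnside Mackey functor $\A_R$ of $R$ has fixed points $\A_R(\ast)=R\times R$, with the group law
\[
(a,c)+(a',c')=(a+a',\,c+c'-aa').
\]
Its structure maps are
\[
\res(a,c)=a^2+2c,\qquad T(c)=(0,c),\qquad b\cdot(a,c)=(ba,b^2c).
\]
The rank map $d\colon\A_R\to\underline{R}$ is the identity on $R$, and is given by $\res$ on fixed points.
\end{definition}

The axioms follow directly from these formulas. For instance, for $\xi=(a,c)$ the right-hand side of the first equation in iii) is
\[
\big((b+b')a,\ (b^2+b'^2)c-bb'a^2+bb'(a^2+2c)\big)=(b+b')\cdot\xi.
\]
The construction is natural in $R$. The geometric fixed points of $\A_R$, that is the cokernel of $T$, are identified with $R$ by the first coordinate.

\begin{example}
The functor $\A_\Z$ is the Burnside Mackey functor of \cite{DO}. The pair $(a,c)$ corresponds to the virtual $\Z/2$-set with $a$ fixed points and $c+\binom a2$ free orbits, and $d$ counts its elements. In general $\A_R(\ast)$ is the group of $2$-typical Witt vectors of length two. The relation between Witt vectors and equivariant algebra is well known, see \cite{Br}.
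\end{example}

The following lemma controls the kernel of the rank map.

\begin{lemma}\label{kernel}
Let $\cO$ be a discrete valuation ring of characteristic $0$ and residue field $k$, in which the valuation of $2$ is odd. Then the reduction map $\A_\cO(\ast)\to\A_k(\ast)$ vanishes on the kernel of $d\colon \A_\cO(\ast)\to\cO$.
\end{lemma}

\begin{proof}
Let $a^2+2c=0$. If $a=0$ then $c=0$. Otherwise the normalized valuation $v$ satisfies $2v(a)=v(2)+v(c)$. Since $v(2)$ is odd, $v(c)$ is odd, and so $v(c)$ and $v(a)$ are both positive.
\end{proof}

\subsection{The Burnside lift of a sum of squares}

The diagonal Hermitian form over $\A_R$ with all $n$ entries equal to $(1,0)$ takes on a vector $x\in R^n$ the value
\[
\Theta(x):=\sum_{i=1}^n x_i\cdot(1,0)=\big(\ell(x),q(x)\big),\qquad
\ell(x)=\sum_i x_i,\quad q(x)=-\sum_{i<j}x_ix_j .
\]
It lifts the classical form, in the sense that
\begin{equation}\label{lift}
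d\Theta(x)=\ell(x)^2+2q(x)=\langle x,x\rangle.
\end{equation}
The linear form $\ell$ is the image of $\Theta$ in the geometric fixed points. The quadratic form $q$ satisfies
\begin{equation}\label{polar}
q(x+y)=q(x)+q(y)+\langle x,y\rangle-\ell(x)\ell(y).
\end{equation}

Over a field of characteristic $2$, the zeros of the classical form are the whole hyperplane $\ell=0$. We now construct a subspace of dimension $h+1$ on which $\Theta$ has only one line of zeros. Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\Z^n$, and set
\[
w=\epsilon_1+\dots+\epsilon_n,\qquad e_i=\epsilon_{2i-1}+\epsilon_{2i},\qquad f_i=\epsilon_{2i}+\epsilon_{2i+1}+\dots+\epsilon_{n-1}
\]
for $1\leq i\leq m$. Each of these vectors has an even number of non-zero coordinates. Modulo $2$ we have
\begin{equation}\label{symplectic}
\langle e_i,e_j\rangle\equiv\langle f_i,f_j\rangle\equiv 0,\qquad \langle e_i,f_j\rangle\equiv\delta_{ij}.
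\end{equation}
We introduce indeterminates $t_1,\dots,t_m$ and the vectors
\[
v_0=\epsilon_1,\qquad v_i=e_i+t_if_i\quad(1\leq i\leq m).
\]
The last coordinate of each of $v_0,\dots,v_m$ is zero.

\begin{proposition}\label{oneline}
Let $k'$ be a finite separable extension of $\F_2(t_1,\dots,t_m)$, and let
\[
x=cw+c_0v_0+\dots+c_mv_m\in (k')^n
\]
with $c,c_0,\dots,c_m\in k'$. If $\Theta(x)=0$, then $c_0=\dots=c_m=0$.
\end{proposition}

\begin{proof}
The form $\ell$ vanishes on $w,v_1,\dots,v_m$ and takes the value $1$ on $v_0$. Thus $c_0=\ell(x)=0$.

The vectors $w,v_1,\dots,v_m$ are pairwise orthogonal, by \eqref{symplectic} and because $\langle w,-\rangle=\ell$. Moreover $q(w)=-\binom n2$ is zero in $k'$, as $4$ divides $n$. Equation \eqref{polar} therefore gives
\[
0=q(x)=\sum_{i=1}^m c_i^2\,q(v_i),\qquad q(v_i)=q(e_i)+t_i+t_i^2q(f_i),
\]
where $q(e_i)$ and $q(f_i)$ lie in $\F_2$. By separability the derivation $\partial/\partial t_j$ extends to $k'$. It kills all squares and sends $q(v_i)$ to $\delta_{ij}$. Applying it to the sum above gives $c_j^2=0$.
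\end{proof}

\section{A local ring of large level}\label{sectwo}

In this section we construct the ring of Theorem \ref{thmA}, and prove that $-1$ is not a sum of $h$ squares in it.

\subsection{The definition of the ring}

Let $R=\Z[t_1,\dots,t_m]_{(2)}$. This is a discrete valuation ring with uniformizer $2$, residue field $\F_2(t_1,\dots,t_m)$ and fraction field $F=\Q(t_1,\dots,t_m)$. We fix an embedding $F\subset\R$. We also let $K$ be the $2$-adic completion of $F$, which contains $\Q_2$.

\begin{definition}\label{defA}
Let $u_0,\dots,u_m$ be indeterminates, and set
\[
\mathbf{x}=w+u_0v_0+\dots+u_mv_m,\qquad S=R[u_0,\dots,u_m]/(\langle\mathbf{x},\mathbf{x}\rangle).
\]
The constant term of $\langle\mathbf{x},\mathbf{x}\rangle$ is $n$, so $\fn=(2,u_0,\dots,u_m)$ is a maximal ideal of $S$. We define $A_r:=S_\fn$.
\end{definition}

The $h+1$ vectors $w,v_0,\dots,v_m$ are linearly independent modulo $2$, by Proposition \ref{oneline} and because $w\neq0$. They are thus linearly independent over $F$. The restriction of $\langle-,-\rangle$ to their span is positive definite, and it defines a smooth quadric $Y\subset\mathbb{P}^h_F$ of dimension $m$. The scheme $\Spec S[\frac12]$ is the affine open subset of $Y$ on which the coefficient of $w$ is non-zero. Over $\R$, the quadric $Y$ is isomorphic to
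\[
Q:=\{y_0^2+\dots+y_h^2=0\}\subset\mathbb{P}^h .
\]

\begin{lemma}\label{basic}
The ring $A_r$ is a normal local domain of dimension $h$, and $s(A_r)\leq n-1$. Its fraction field is $F(Y)$, which has level $h$.
\end{lemma}

\begin{proof}
The polynomial $\langle\mathbf{x},\mathbf{x}\rangle$ is monic in $u_0$ and irreducible over $F$. Hence $S$ is a domain containing $R$, with fraction field $F(Y)$. The ring $A_r$ is a hypersurface in a regular local ring of dimension $m+2$, so it is Cohen--Macaulay of dimension $m+1=h$.

For normality it remains to check regularity in codimension one. The ring $S[\frac12]$ is smooth over $F$. Modulo $2$ we have $\ell(\mathbf{x})\equiv u_0$ and $\langle\mathbf{x},\mathbf{x}\rangle\equiv u_0^2$, so the only prime of height one containing $2$ is $\fp=(2,\ell(\mathbf{x}))$. Modulo $\fp$ the element $q(\mathbf{x})$ equals $\sum_{i\geq1}u_i^2q(v_i)$, which is non-zero. By \eqref{lift} we have $2=-\ell(\mathbf{x})^2/q(\mathbf{x})$ in $S_\fp$. The maximal ideal of $S_\fp$ is therefore generated by $\ell(\mathbf{x})$.

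The vector $\mathbf{x}\in A_r^n$ is isotropic with last coordinate $1$, so $s(A_r)\leq n-1$. By (P) the level of $F(Y)$ is then at most $h$. It is at least $h$ since $F(Y)$ embeds in $\R(Q)$, which has level $h$ by (P).
\end{proof}

The Burnside lift enters through the next result. It says that every point of odd degree on $Y_K$ specializes to $\fn$.

\begin{proposition}\label{oddpoints}
Let $L$ be an extension of $K$ of odd degree, with valuation ring $\cO_L$. Every $F$-algebra map $\varphi\colon S[\frac12]\to L$ restricts to a map $S\to\cO_L$, which extends to a local homomorphism $A_r\to\cO_L$.
\end{proposition}

\begin{proof}
Since $K$ is complete, $[L:K]$ is the product of the ramification index and the residue degree. Both are therefore odd. Thus $2$ has odd valuation in $\cO_L$, and the residue field $k_L$ is separable over $\F_2(t_1,\dots,t_m)$.

Rescale $(1,\varphi(u_0),\dots,\varphi(u_m))$ to a unimodular vector $(c,c_0,\dots,c_m)$ over $\cO_L$. The vector
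\[
x=cw+c_0v_0+\dots+c_mv_m\in\cO_L^n
\]
is isotropic, so $\Theta(x)$ lies in the kernel of $d$ by \eqref{lift}. Lemma \ref{kernel} shows that $\Theta(\bar x)=0$ over $k_L$. By Proposition \ref{oneline}, all of $c_0,\dots,c_m$ lie in the maximal ideal $\fm_L$. Then $c$ is a unit, and $\varphi(u_i)=c_i/c$ lies in $\fm_L$ for every $i$. Hence $\varphi(S)\subset\cO_L$, and the preimage of $\fm_L$ in $S$ is $\fn$.
\end{proof}

\subsection{Rational maps between quadrics without real points}

The following lemma is a special case of a known consequence of Rost's degree formula, see \cite{Me}. Over the real numbers it has a short topological proof, which we include. By convention a rational map that is not dominant has degree $0$.

\begin{lemma}\label{odddegree}
Every rational map $f\colon Y\dashrightarrow Q_F$ has odd degree.
\end{lemma}

\begin{proof}
The degree is unchanged by extending scalars to $\R$, where we may identify $Y$ with $Q$. Let $X$ be a smooth, projective, geometrically connected real variety of dimension $m$ without real points. Complex conjugation $\sigma$ acts freely on $X(\C)$, and the orbit space is a closed manifold of dimension $2m$. Let $\omega\in H^1(X(\C)/\sigma;\F_2)$ be the class of the double cover, and set
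\[
\nu(X):=\langle\omega^{2m},[X(\C)/\sigma]\rangle\in\F_2 .
\]
A morphism $g\colon X\to X'$ of such varieties pulls $\omega$ back to $\omega$. Counting the preimages of a general point shows that it has degree $\deg g$ modulo $2$ on orbit spaces. Thus $\nu(X)=\deg(g)\,\nu(X')$.

The space $Q(\C)$ is the Grassmannian of oriented planes in $\R^{m+2}$, and $\sigma$ reverses the orientation. So $Q(\C)/\sigma=\Gr_2(\R^{m+2})$, and $\omega$ is the first Stiefel--Whitney class of the tautological bundle. By Pieri's formula, $\nu(Q)$ is the parity of the number of standard tableaux of shape $(m,m)$, which is the Catalan number $C_m$ (compare \cite{St}). The recursion $C_{j+1}=\sum_iC_iC_{j-i}$ gives $C_{2j+1}\equiv C_j$ modulo $2$. Since $m=2^{r-1}-1$, we get $\nu(Q)=1$.

By resolution of indeterminacies there is a smooth projective real variety $Z$ with a birational morphism $Z\to Q$, such that $f$ lifts to a morphism $Z\to Q$. The first morphism gives $\nu(Z)=1$, and the second gives $\nu(Z)=\deg f$ in $\F_2$.
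\end{proof}

\subsection{The lower bound for the level}

\begin{theorem}\label{lower}
The level of $A_r$ is greater than $h$.
\end{theorem}

\begin{proof}
Suppose that $1+a_1^2+\dots+a_h^2=0$ in $A_r$, and choose $p\in S\setminus\fn$ such that all the $a_j$ lie in $S[\frac1p]$. Let $U\subset Q_F$ be the affine quadric $1+y_1^2+\dots+y_h^2=0$. The elements $a_j$ define a morphism
\[
f\colon\Spec S[\tfrac1{2p}]\longrightarrow U .
\]
By Lemma \ref{odddegree} it is dominant of odd degree. There is therefore a dense open subset $U'\subset U$ over which $f$ is finite and flat of odd degree.

Since $h\geq 4$, the set $U(K)$ contains the point
\[
\big(\tfrac{\sqrt{-7}}2,\tfrac12,\tfrac12,\tfrac12,0,\dots,0\big),
\]
whose first coordinate is not integral. As $U$ is smooth and geometrically irreducible, the implicit function theorem shows that every $2$-adic neighbourhood of this point is Zariski dense in $U_K$. We can thus choose $y\in U'(K)$ whose first coordinate $y_1$ is not integral.

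The fibre of $f$ over $y$ is the spectrum of a $K$-algebra of odd dimension. One of its residue fields $L$ has odd degree over $K$. We obtain an $F$-algebra map $\varphi\colon S[\frac1{2p}]\to L$ with $\varphi(a_1)=y_1$. By Proposition \ref{oddpoints}, $\varphi$ sends $S$ into $\cO_L$ and $p$ to a unit. Hence $y_1=\varphi(a_1)$ is integral, which is a contradiction.
\end{proof}

\section{Approximation of isotropic vectors}\label{secthree}

We now turn to upper bounds. In this section $A$ is a noetherian local ring whose maximal ideal $\fm$ contains $2$. Our goal is the following result.

\begin{theorem}\label{upper}
Let $x\in A^n$ be a unimodular isotropic vector. Suppose that either
\begin{enumerate}[i)]
\item the coordinates of $x$ are not all congruent modulo $\fm$, or
\item $\dim A<h$.
\end{enumerate}
Then $s(A)\leq h$.
\end{theorem}

Let $\widehat A$ be the $2$-adic completion of $A$. It is a noetherian local $\Z_2$-algebra, faithfully flat over $A$ and of the same dimension. If $2$ is nilpotent in $A$, then $A=\widehat A$, and the isotropic vector $(\sqrt{-7},1,1,1,2)$ shows that $s(A)\leq4\leq h$. We assume from now on that $2$ is not nilpotent.

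\subsection{The graph of isotropic vectors}

Set $B=A[\frac12]$ and $\widehat B=\widehat A[\frac12]$. The ring $\widehat B$ is a $\Q_2$-algebra, faithfully flat over $B$. Its primes are non-maximal primes of $\widehat A$, so
\begin{equation}\label{dimB}
\dim\widehat B\leq\dim A-1 .
\end{equation}
We make $\widehat B$ a topological ring by taking the images of the ideals $2^N\widehat A$ as a basis of neighbourhoods of $0$. The subring $B$ is dense. Since $1+2^N\widehat A$ is a group of units for every $N\geq1$, the units of $\widehat B$ form an open set on which inversion is continuous.

\begin{definition}
Let $\Gamma$ be the graph whose vertices are the unimodular isotropic vectors of $\widehat B^n$, with an edge between $y$ and $y'$ whenever $\langle y,y'\rangle$ is a unit. A vertex is constant if it lies in $\Q_2^n$.
\end{definition}

The cone $\langle y,y\rangle=0$ over $\Q_2$ is geometrically irreducible and has a smooth rational point. The constant vertices are therefore Zariski dense in it. The cone is not contained in a union of two hyperplanes, so any two constant vertices have a common neighbour. We let $\Gamma_0$ be the component of $\Gamma$ that contains the constant vertices.

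\begin{lemma}\label{approx}
If a vertex $y$ is a limit of isotropic vectors of $B^n$, then so is every vertex in the component of $y$.
\end{lemma}

\begin{proof}
It suffices to treat a neighbour $y'$ of $y$. Choose isotropic vectors $y_j\in B^n$ converging to $y$, and arbitrary vectors $z_j\in B^n$ converging to $y'$. For large $j$ the element $\langle y_j,z_j\rangle$ is a unit of $\widehat B$, and hence of $B$ by faithful flatness. The vectors
\[
z_j-\frac{\langle z_j,z_j\rangle}{2\langle y_j,z_j\rangle}\,y_j\ \in\ B^n
\]
are isotropic. They converge to $y'$ because $\langle z_j,z_j\rangle$ converges to $\langle y',y'\rangle=0$.
\end{proof}

Approximation allows us to apply Pfister's theorem for fields inside the ring $A$.

\begin{proposition}\label{halving}
If some vertex of $\Gamma_0$ lies in $B^n$, then $s(A)\leq h$.
\end{proposition}

\begin{proof}
The function field of the cone $\langle X,X\rangle=0$ over $\Q$ has level at most $n-1$, and hence at most $h$ by (P). There are thus polynomials $P_0,\dots,P_h\in\Q[X_1,\dots,X_n]$ such that $\langle X,X\rangle$ divides $P_0^2+\dots+P_h^2$ but does not divide $P_0$. We write $P=(P_0,\dots,P_h)$.

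By Zariski density there is a constant vertex $y$ with $P_0(y)\neq0$. After multiplying $P$ by a power of $2$, we may assume that $P(y)$ is a unimodular vector of $\Z_2^{h+1}$. It is isotropic. Choose $N\geq1$ such that $2^N$ annihilates the kernel of $A\to B$, and choose $c\in\Z^{h+1}$ congruent to $P(y)$ modulo $2^N$. Some coordinate of $c$ is odd, and $2^N$ divides $\langle c,c\rangle$.

By Lemma \ref{approx}, $y$ is a limit of isotropic vectors $y'\in B^n$. The vectors $P(y')\in B^{h+1}$ are isotropic. For $y'$ close enough to $y$, the coordinates of
\[
2^{-N}(P(y')-c)\in B^{h+1}
\]
lie in the image of $\widehat A$. They then lie in the image of $A$, since faithful flatness makes the map $\operatorname{coker}(A\to B)\to\operatorname{coker}(\widehat A\to\widehat B)$ injective. So $P(y')$ is the image of a vector
\[
z=c+2^Ne,\qquad e\in A^{h+1}.
\]
This vector is unimodular, and $\langle z,z\rangle=2^Ng$ for some $g\in A$. As $\langle z,z\rangle$ vanishes in $B$, so does $g$. By the choice of $N$ we conclude that $\langle z,z\rangle=0$ in $A$.
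\end{proof}

\subsection{Connectivity in small dimension}

We show that $\Gamma$ is connected when $\dim A<h$. This is a form of the classical transitivity of the elementary orthogonal group in the stable range, see \cite{MKV}. We give a direct proof, starting from a standard lemma (compare \cite{EO}).

\begin{lemma}\label{avoid}
Let $E$ be a noetherian $\Q$-algebra of dimension less than $m$, and let $c_0,\dots,c_m\in E$. There are integers $\lambda_1,\dots,\lambda_m$ such that $c_0$ lies in the radical of the ideal $(c_1+\lambda_1c_0,\dots,c_m+\lambda_mc_0)$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_1,\dots,\lambda_{j-1}$ have been chosen, and let $I_{j-1}$ be the ideal generated by the elements $c_i+\lambda_ic_0$ with $i<j$. A prime that does not contain $c_0$ contains $c_j+\lambda c_0$ for at most one integer $\lambda$. We can therefore choose $\lambda_j$ so that $c_j+\lambda_jc_0$ avoids all those minimal primes over $I_{j-1}$ which do not contain $c_0$. By induction, every prime that contains $I_j$ but not $c_0$ has height at least $j$. For $j=m$ there is no such prime.
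\end{proof}

\begin{proposition}\label{connected}
If $\dim A<h$, then $\Gamma=\Gamma_0$.
\end{proposition}

\begin{proof}
By \eqref{dimB}, Lemma \ref{avoid} applies to $\widehat B$. In $\Q_2$ the element $-1$ is a sum of four squares. By the four-square identity, the sum of four squares is isometric to its negative over $\Q_2$. As $8$ divides $n$, there are $\Q_2$-linear coordinates $a_0,\dots,a_m,b_0,\dots,b_m$ in which
\[
\langle y,y\rangle=2(a_0b_0+\dots+a_mb_m).
\]
For $i\neq j$ and $\lambda\in\widehat B$ consider the isometries
\begin{align*}
E_{ij}(\lambda)&\colon\quad a_i\mapsto a_i+\lambda a_j,\qquad b_j\mapsto b_j-\lambda b_i,\\
G_{ij}(\lambda)&\colon\quad b_i\mapsto b_i+\lambda a_j,\qquad b_j\mapsto b_j-\lambda a_i,
\end{align*}
which leave the other coordinates unchanged. They act on $\Gamma$. Each fixes a constant vertex, namely a coordinate vector whose index is neither $i$ nor $j$. Hence they preserve $\Gamma_0$, and it suffices to move a given vertex $(a,b)$ into $\Gamma_0$ by a sequence of them.

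Let $I=(b_0,\dots,b_m)$. This ideal is unchanged by the maps $E_{ij}(\lambda)$, and $a$ is unimodular modulo $I$. We proceed in four steps.
\begin{enumerate}[1)]
\item By Lemma \ref{avoid}, suitable maps $E_{i0}$ make $(a_1,\dots,a_m)$ unimodular modulo $I$. Using maps $E_{0i}$ and then maps $E_{i0}$, we arrange that $a\equiv(1,0,\dots,0)$ modulo $I$.
\item By Lemma \ref{avoid}, suitable maps $E_{0i}$ put $b_0$ in the radical of $(b_1,\dots,b_m)$. They change $a_0$ by multiples of $a_1,\dots,a_m$, so that still $a_0\equiv1$ modulo $I$. Now $(a_0,b_1,\dots,b_m)$ is unimodular.
\item We apply Lemma \ref{avoid} to $a_0,b_1,\dots,b_m$. It shows that suitable maps $G_{i0}$ make $(b_1,\dots,b_m)$ unimodular.
\item Suitable maps $E_{i0}$ then make $b_0=1$.
\end{enumerate}
The resulting vertex is a neighbour of the constant vertex with $a_0=1$ and all other coordinates zero.
\end{proof}

\begin{proof}[Proof of \ref{upper}]
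The image of $x$ in $B^n$ is a vertex of $\Gamma$. By Proposition \ref{halving} it suffices to show that it lies in $\Gamma_0$. In case ii) this is Proposition \ref{connected}.

In case i), consider the constant vertices $y$ obtained by permuting the coordinates of
\[
(\sqrt{-7},1,1,1,2,0,\dots,0)\in\Z_2^n .
\]
The residues of the elements $\langle x,y\rangle\in\widehat A$ are the sums $\sum_{i\in J}\bar x_i$, where $J$ runs through the four-element subsets of $\{1,\dots,n\}$. If they all vanished, then comparing subsets that differ in one element would show that all the $\bar x_i$ are equal. So $\langle x,y\rangle$ is a unit for some such $y$, and $x$ lies in $\Gamma_0$.
\end{proof}

\section{Application to the levels of local rings}\label{secmain}

We first isolate what \S\ref{secthree} says about levels. The first assertion below is the noetherian local case of Baeza's theorem \cite{Ba75}, for residue characteristic $2$.

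\begin{proposition}\label{gap}
Let $A$ be a noetherian local ring of residue characteristic $2$ with $h<s(A)<n$. Then $s(A)=n-1$, and $\dim A\geq h$.
\end{proposition}

\begin{proof}
If $s(A)\leq n-2$, there is an isotropic vector in $A^n$ with first coordinate $1$ and last coordinate $0$. Theorem \ref{upper} i) gives $s(A)\leq h$, a contradiction. So $s(A)=n-1$, and $A^n$ contains a unimodular isotropic vector. Theorem \ref{upper} ii) now rules out $\dim A<h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take the ring $A_r$ of Definition \ref{defA}. By Lemma \ref{basic} and Theorem \ref{lower} we have $h<s(A_r)\leq n-1$. Proposition \ref{gap} gives $s(A_r)=n-1$. The other properties are contained in Lemma \ref{basic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
The ring $D=D_{n-1}$ is a domain whose fraction field has level $h$, by (P). Thus $h\leq s(D_\fp)\leq n-1$ for every prime $\fp$. Let $\fp_0$ be the maximal ideal $(2,x_1-1,\dots,x_{n-1}-1)$.

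The first $n-1$ coordinates of $\mathbf{x}$ define a ring map $D\to A_r$. They are all congruent to $1$ modulo $\fn$, so this map extends to $D_{\fp_0}\to A_r$. Hence $s(D_{\fp_0})\geq s(A_r)=n-1$.

Now let $\fp\neq\fp_0$. If $2\in\fp$, the coordinates of the isotropic vector $(x_1,\dots,x_{n-1},1)$ are not all congruent modulo $\fp$, and $s(D_\fp)\leq h$ by Theorem \ref{upper} i). If $2\notin\fp$, the same bound follows from (K).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $A$ be a noetherian local ring whose level $s$ is finite and is neither $3$ nor a power of $2$. By (K) its residue characteristic is $2$. There is an $r\geq3$ with $2^{r-1}<s<2^r$, and Proposition \ref{gap} shows that $s=2^r-1$ and $\dim A\geq2^{r-1}$.

Conversely, every power of $2$ is the level of a field by (P), the ring $\Z/4$ has level $3$ and dimension $0$, and $A_r$ has level $2^r-1$ and dimension $2^{r-1}$. Passing from a noetherian local ring $A$ to $A[[z]]$ raises the dimension by one. It preserves the level because $A$ is a retract of $A[[z]]$. This realizes all the pairs in the statement.
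\end{proof}

\begin{remark}
Over a field of characteristic different from $2$, an isotropic Pfister form is hyperbolic. The ring $A_r$ shows how far this can fail over a normal local domain of residue characteristic $2$. The Pfister form $x_1^2+\dots+x_n^2$ has the unimodular isotropic vector $\mathbf{x}$, and it is hyperbolic over the fraction field. By Theorems \ref{lower} and \ref{upper} i), however, every unimodular isotropic vector of $A_r^n$ reduces to a multiple of $w$. The form therefore has no totally isotropic direct summand of rank two.
\end{remark}

\begin{thebibliography}{MKV88}

\bibitem[Ba75]{Ba75} R. Baeza, \emph{\"Uber die Stufe eines semi-lokalen Ringes}, Math. Ann. \textbf{215} (1975), 13--21.

\bibitem[Ba78]{Ba78} R. Baeza, \emph{Quadratic forms over semilocal rings}, Lecture Notes in Math. 655, Springer, 1978.

\bibitem[Br05]{Br} M. Brun, \emph{Witt vectors and Tambara functors}, Adv. Math. \textbf{193} (2005), 233--256.

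\bibitem[DLP80]{DLP} Z. D. Dai, T. Y. Lam and C. K. Peng, \emph{Levels in algebra and topology}, Bull. Amer. Math. Soc. (N.S.) \textbf{3} (1980), 845--848.

\bibitem[DO17]{DO} E. Dotto and C. Ogle, \emph{$K$-theory of Hermitian Mackey functors and a reformulation of the Novikov conjecture}, arXiv preprint, 2017.

\bibitem[EO67]{EO} D. Estes and J. Ohm, \emph{Stable range in commutative rings}, J. Algebra \textbf{7} (1967), 343--362.

\bibitem[Kn71]{Kn} M. Knebusch, \emph{Runde Formen \"uber semilokalen Ringen}, Math. Ann. \textbf{193} (1971), 21--34.

\bibitem[MKV88]{MKV} B. A. Magurn, W. van der Kallen and L. N. Vaserstein, \emph{Absolute stable rank and Witt cancellation for noncommutative rings}, Invent. Math. \textbf{91} (1988), 525--542.

\bibitem[Me03]{Me} A. Merkurjev, \emph{Steenrod operations and degree formulas}, J. Reine Angew. Math. \textbf{565} (2003), 13--26.

\bibitem[Pf65]{Pf65} A. Pfister, \emph{Zur Darstellung von $-1$ als Summe von Quadraten in einem K\"orper}, J. London Math. Soc. \textbf{40} (1965), 159--165.

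\bibitem[Pf95]{Pf95} A. Pfister, \emph{Quadratic forms with applications to algebraic geometry and topology}, London Math. Soc. Lecture Note Ser. 217, Cambridge University Press, 1995.

\bibitem[St82]{St} R. E. Stong, \emph{Cup products in Grassmannians}, Topology Appl. \textbf{13} (1982), 103--113.

\end{thebibliography}

\end{document}
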